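# Universality and self-similarity for critical quasiperiodic Schrödinger cocycles with typical frequency

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that for almost every frequency there is a single universality class of critical energies of acceleration one. At any such energy of any analytic one-frequency Schrödinger operator, the integrated density of states is asymptotically a rescaled copy of that of the critical Almost Mathieu Operator. For the same frequencies we prove Hofstadter's recursive description of the critical Almost Mathieu spectrum, with copies given by $C^1$ diffeomorphisms. The proof rests on *a priori* bounds for renormalization which survive unbounded partial quotients.

## 1. Introduction

Let $\alpha\in(0,1)$ be irrational and let $A:\mathbb R/\mathbb Z\to \mathrm{SL}(2,\mathbb R)$ be real analytic. The *cocycle* $(\alpha,A)$ is the map $(x,w)\mapsto(x+\alpha,A(x)w)$, with iterates $(n\alpha,A_n)$. For small $y$, let $L(y)$ be the Lyapunov exponent of $(\alpha,A(\cdot+iy))$. It is an even function of $y$. The main example is
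$$S_{v,E}(x)=\begin{pmatrix}E-v(x)&-1\\1&0\end{pmatrix},$$
which describes the operator $u(n)\mapsto u(n+1)+u(n-1)+v(x+n\alpha)u(n)$. We write $N_v$ for its integrated density of states.

Avila and Krikorian [AK] showed by renormalization that, for almost every $\alpha$ and $E$, this cocycle is reducible or nonuniformly hyperbolic. The boundary between the two behaviors is located by the following result.

**Proposition 1.1** (Avila [A]). *The function $L(y)$ is convex and piecewise affine, with slopes in $2\pi\mathbb Z$. If it is positive and affine near $y_0$, then $(\alpha,A(\cdot+iy_0))$ is uniformly hyperbolic.*

We call $(\alpha,A)$ *critical* if it is homotopic to the identity and $L(y)=2\pi|y|$ for small $y$. In the terminology of [A], this means critical with acceleration one. The model is $v=2\cos2\pi x$, for which every energy in the spectrum is critical [A]. We denote its spectrum by $\Sigma_\alpha$ and its integrated density of states by $N_\alpha$.

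Critical cocycles have long been expected to obey universal scaling laws, governed by the dynamics of renormalization [OP], [KK]. We prove this for the following frequencies. Let $a_n$ be the partial quotients of $\alpha$ and $q_n$ the denominators of its convergents. Write $\alpha\in\mathrm{KL}$ if
$$\ln q_n=O(n)\quad\text{and}\quad \ln a_n=o(n).$$
By the Khinchin–Lévy theorem, $\mathrm{KL}$ has full Lebesgue measure. Its elements are Diophantine, and membership depends only on the tail of the continued fraction.

**Theorem A.** *Let $\alpha\in\mathrm{KL}$, let $v$ be analytic, and let $(\alpha,S_{v,E_0})$ be critical. Then there are $\kappa>0$ and $E_1\in\Sigma_\alpha$, with $N_\alpha(E_1)-N_v(E_0)\in\mathbb Z+\alpha\mathbb Z$, such that as $s\to0$,*
$$N_v(E_0+s)-N_v(E_0)=N_\alpha\big(E_1+\kappa s+o(s)\big)-N_\alpha(E_1).$$

*Remark* 1.1. The potential need not be close to the cosine, and the energies near $E_0$ need not be critical. In particular the theorem applies at mobility edges of acceleration one.

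### 1.1. The Almost Mathieu Operator

The next theorem shows that the scaling law in Theorem A depends only on the class of $N_v(E_0)$ modulo $\mathbb Z+\alpha\mathbb Z$, together with a choice of side when this class is zero. It also compares different frequencies.

**Theorem B.** *Let $\alpha,\alpha'\in\mathrm{KL}$ and $\varrho>0$ satisfy $\mathbb Z+\alpha'\mathbb Z=\varrho(\mathbb Z+\alpha\mathbb Z)$. Let $E\in\Sigma_\alpha$ and $E'\in\Sigma_{\alpha'}$ satisfy*
$$\gamma:=N_{\alpha'}(E')-\varrho N_\alpha(E)\in\mathbb Z+\alpha'\mathbb Z .$$
*If $N_\alpha(E)\in\mathbb Z+\alpha\mathbb Z$, then $E$ and $E'$ are endpoints of gaps (possibly unbounded), and we assume that both are left endpoints or both are right endpoints. Then there is an increasing $C^1$ diffeomorphism $h$ between neighborhoods of $E$ and $E'$ such that*
$$h(E)=E',\qquad N_{\alpha'}\circ h=\varrho N_\alpha+\gamma .$$
*In particular $h$ maps $\Sigma_\alpha$ locally onto $\Sigma_{\alpha'}$.*

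**Corollary 1.2** (Hofstadter's rules). *Let $\alpha\in\mathrm{KL}$, $\alpha<1/2$. The gaps labelled $\alpha$ and $1-\alpha$ cut $\Sigma_\alpha$ into three parts. The outer parts are images of $\Sigma_{\{1/\alpha\}}$, and the central part is an image of $\Sigma_{\{\alpha/(1-2\alpha)\}}$, under $C^1$ diffeomorphisms of the line.*

*Proof.* Apply Theorem B with $\varrho=1/\alpha$, respectively $\varrho=1/(1-2\alpha)$, and with $\gamma$ constant on the part considered. On the spectrum, the local maps are determined by the density of states. Cut the part along finitely many gaps into pieces on which they are defined, and interpolate across these gaps. ∎

In the same way, $\varrho=1$ shows that $\Sigma_\alpha$, placed on a circle, is the minimal set of a $C^1$ Denjoy diffeomorphism with rotation number $\alpha$.

These rules were proposed by Hofstadter [H] on numerical grounds. Helffer and Sjöstrand [HS] obtained a recursive description of $\Sigma_\alpha$ when all partial quotients are large. Buslaev and Fedotov [BF] showed that monodromization preserves suitable classes of trigonometric polynomials. For the golden mean, Koch and Kocić found two periodic orbits of renormalization with computer assistance and formulated universality conjectures [K], [KK]. Recent bounds on the dimension of $\Sigma_\alpha$ are in [BJK], [QW]. Our proof also shows that all gaps of $\Sigma_\alpha$ are open, which is known by work of Borgnia and Faust (see [BFL]).

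*Remark* 1.2. We do not treat higher acceleration, and we do not know whether an arithmetic condition is necessary.

### 1.2. Outline of the proof

A renormalization step with partial quotient $a$ may distort by a factor $e^{Ca}$. For typical $\alpha$ one has $a_n>n\ln n$ infinitely often, so these losses cannot be absorbed by an exponential contraction. We replace them by losses polynomial in $a$, which do not accumulate.

1. Critical cocycles are conjugate to members of an explicit compact family with two essential parameters (§§2–3). The gluing argument is modelled on the straightening theorem of Douady and Hubbard. Our conjugacies play the role of the minimal entire solutions of [BF].
2. We bound these conjugacies in a complex strip, with absolute constants (§4).
3. A critical cocycle has a unique invariant positive matrix measure, whose mass decays exponentially under renormalization (§5). Its Cauchy transform gives the direction in which the rotation number is constant.
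4. This direction is differentiable transversally, so the curves of constant rotation number have $C^1$ holonomy (§6). Sliding along them gives both theorems (§7).

## 2. Normal forms

### 2.1. Conventions

Let $e(z)=e^{2\pi iz}$, $\Omega=\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$ and $R_\theta=e^{2\pi\theta\Omega}$. A *conjugacy* is an analytic map $B:\mathbb R\to\mathrm{SL}(2,\mathbb R)$ with $B(x+1)=\pm B(x)$. It replaces $A$ by $B(\cdot+\alpha)AB^{-1}$. Invariant line fields and conformal structures are understood to be real analytic and $1$-periodic. A *solution* along an orbit $x_j=x_0+j\alpha$ is a sequence with $w(j+1)=A(x_j)w(j)$.

Let $\nu\in\mathbb R/\mathbb Z$ be twice the fibered rotation number, and call elements of $\mathbb Z+\alpha\mathbb Z$ *resonant*. We use the following standard facts [JM], [J].

- The number $\nu$ is continuous. It is unchanged by $A\mapsto\pm A(\cdot+\tau)$, and a conjugacy adds a resonant number to it.
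- Uniform hyperbolicity is open in $(\alpha,A)$. On uniformly hyperbolic cocycles, $\nu$ is resonant and locally constant in $A$. Every other cocycle has a nonzero bounded solution along some orbit.
- One has $N_v(E)=1-\nu(S_{v,E})$. The spectrum is the support of $dN_v$, and is the set where $S_{v,E}$ is not uniformly hyperbolic.

Also $N_\alpha(-E)=1-N_\alpha(E)$.

### 2.2. A compact family

For $\sigma\in\mathbb R$ and $b>0$ put
$$J=\begin{pmatrix}0&-\sigma^2\\1&0\end{pmatrix},\quad Z(x)=\begin{pmatrix}\sigma\cos2\pi x&\sigma^2\sin2\pi x\\ \sin2\pi x&-\sigma\cos2\pi x\end{pmatrix},\quad V_b=\begin{pmatrix}0&-b\\1/b&0\end{pmatrix},$$
$$W=\sqrt{1+\sigma^2}\,\mathrm{id}+Z,\qquad A_{b,\sigma,t}(x)=V_b\,e^{tJ}\,W(x).$$
Write $A^\pm$ for the coefficient of $e(\pm x)$ in a trigonometric polynomial $A$. We have
$$e^{tJ}Z(x)=Z(x+\sigma t/2\pi),\qquad e^{tJ}W(x)e^{-tJ}=W(x+\sigma t/\pi).\tag{2.1}$$
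Hence $|\operatorname{tr}A_{b,\sigma,t}^+|=|b-\sigma^2/b|/2$. This equals $1$ for $b=1+\sqrt{1+\sigma^2}$. With this choice of $b$, we write $A_p$ for $A_{b,\sigma,t}$, where $p=(\sigma,t)$. Direct computation gives the following.

**(P1)** $A_{(0,t)}$ is conjugate by a constant to the Schrödinger cocycle with potential $2\sin 2\pi x$ and energy $-2t$.

**(P2)** $U_t:=A_p^{-1}\partial_tA_p$ satisfies $\Omega^{-1}U_t=W^T\operatorname{diag}(1,\sigma^2)W\ge0$. If $\sigma\ne0$, then $A_{(\sigma,t+\pi/|\sigma|)}=-A_{(\sigma,t)}$.

**(P3)** If $|\sigma|\le1$ and $|\sigma t|\le\pi/2$, the upper left entry of $A_p$ has modulus at least $c|t|-C$, and the other entries are bounded. So there is an absolute $t_0$ such that $A_p$ is uniformly hyperbolic if moreover $|t|\ge t_0$.

**(P4)** Let $\sigma>0$ and $D_r=\operatorname{diag}(e^r,e^{-r})$. Up to a constant conjugacy,
$$A_p=D_{r'}R_{\theta+x/2}D_rR_{-x/2},\qquad \sinh r=\sigma,\quad \sinh r'=1/\sigma,\quad \theta=\tfrac14+\tfrac{\sigma t}{2\pi}.$$
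The conjugacy $D_rR_{-x/2}$ turns this into $D_rR_{\theta-\alpha/2}R_{-x/2-\theta}D_{r'}R_{x/2+\theta}$. Since $A_{(-\sigma,t)}(x)=A_{(\sigma,t)}(\frac12-x)$, this exchanges $\sigma$ with $-1/\sigma$. In particular
$$\nu(A_{(-1,t-\pi\alpha)})=\nu(A_{(1,t)})-\alpha.\tag{2.2}$$

Let $\tilde\nu(\sigma,t)$ be the continuous real lift of $\nu(A_p)$ with $\tilde\nu(0,t)=N_\alpha(2t)$. By (P2) it is nondecreasing in $t$, and for $\sigma\neq0$ it gains $1$ over each period $\pi/|\sigma|$. Put $\sigma_0=\pi/(2t_0+2)$. By (P3), for $|\sigma|\le\sigma_0$ it equals $0$ on $[-t_0-1,-t_0]$ and $1$ on $[t_0,t_0+1]$. Fix an absolute $t_*\ge t_0+1$ such that $\tilde\nu(\sigma,-t_*)<0$ and $\tilde\nu(\sigma,t_*)>1$ for $\sigma_0\le|\sigma|\le1$.

Let $K=K_\alpha$ be the set of $p\in[-1,1]\times[-t_*,t_*]$ for which $(\alpha,A_p)$ is not uniformly hyperbolic. The cocycles $(\alpha,\pm A_p(\cdot+\tau))$ with $p\in K_\alpha$ are called *normal*. Allowing all $\alpha\in[0,1]$, they form a compact set.

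**Lemma 2.1.** *Normal cocycles with irrational frequency are critical. Critical cocycles, and normal cocycles with any frequency, have no invariant line field and no invariant conformal structure.*

*Proof.* For a trigonometric polynomial of degree one, $\det A^+=0$, and so
$$L(y)-2\pi|y|\to\ln|\operatorname{tr}A^+|\quad\text{as }|y|\to\infty.\tag{2.3}$$
For a normal cocycle, Proposition 1.1 gives $L(y)=\max\{L(0),2\pi|y|\}$, and then $L(0)=0$. An invariant line field or conformal structure conjugates $A$ to triangular matrices or to rotations, with multipliers of winding number zero. For irrational $\alpha$ this makes $L$ constant near $0$.

Let $\alpha$ be rational with denominator $q$. Then $\operatorname{tr}A_q$ is $1/q$-periodic, so it equals $\Delta-2\cos2\pi(qx+\tau)$. Its modulus is at most $2$ somewhere.

An invariant line field gives a real analytic $1/q$-periodic eigenvalue $\chi$ with $(\chi-\chi^{-1})^2=(\operatorname{tr}A_q)^2-4$. This forces $|\Delta|=4$. Then $\chi-\chi^{-1}$ has exactly one zero per period, and it is simple, which is impossible.

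An invariant conformal structure gives $\operatorname{tr}A_q=2\cos2\pi\varphi$ with $\varphi$ analytic and periodic. This forces $\Delta=0$ and $\varphi'=\pm q$, which is also impossible. ∎

### 2.3. Straightening

A *frame* is a $1$-periodic holomorphic map $\Gamma:\{0<\Im z<h\}\to\mathrm{SL}(2,\mathbb C)$ with
$$A(z)\Gamma(z)=\Gamma(z+\alpha)\operatorname{diag}\big(\lambda e(-z),\lambda^{-1}e(z)\big),\qquad|\lambda|=1.$$
A cocycle homotopic to the identity which has a frame is critical. Conversely, a critical cocycle with Diophantine frequency has a frame. Indeed, by Proposition 1.1 it is uniformly hyperbolic for $0<\Im z<h$. The invariant line bundles are holomorphic, hence trivial. The expanding multiplier has winding number $-1$, and a cohomological equation reduces it to $\lambda e(-z)$.

For a normal cocycle the splitting extends to $i\infty$, where $e(z)A(z)$ tends to a matrix of rank one with nonzero trace. We thus get a *canonical frame*, defined in the upper half-plane and holomorphic at $i\infty$ as a function of $e(z)$. Any other frame, even if periodic only up to sign, differs from it by a factor $\operatorname{diag}(de(kz),d^{-1}e(-kz))$ with $2k\in\mathbb Z$.

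**Lemma 2.2.** *Let $(\alpha,A)$ be critical, with a frame $\Gamma$. There is a conjugacy $B$ to a normal cocycle such that $B\Gamma$ extends to the upper half-plane and is $O(e^{2\pi\Im z})$.*

*Proof.* Let $\Gamma^*(z)=\overline{\Gamma(\bar z)}$. For $2k\in\mathbb Z$, let $H_k$ be the space of holomorphic $f:\{|\Im z|<h\}\to\mathbb C^2$ with $f(z+1)=(-1)^{2k}f(z)$, such that $\Gamma^{-1}f$ and $(\Gamma^*)^{-1}f$ extend to the upper and lower half-plane respectively, with growth $O(e^{2\pi k|\Im z|})$.

Then $H_k=H^0(\mathcal V\otimes\mathcal O(2k))$ for a rank two bundle $\mathcal V$ on the Riemann sphere with trivial determinant. By the Birkhoff–Grothendieck theorem, $\mathcal V=\mathcal O(m)\oplus\mathcal O(-m)$ with $m\ge0$. Each $H_k$ is invariant under $f\mapsto\overline{f(\bar z)}$. So we can choose real $f_1\in H_{-m/2}$ and $f_2\in H_{m/2}$ with $\det(f_1,f_2)=1$. Put $B=(f_1,f_2)^{-1}$.

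The entries of the conjugated cocycle are, up to sign, the functions $\det(f_i(z+\alpha),A(z)f_j(z))$. They are entire and periodic, and their growth makes them trigonometric polynomials. The degree is at most $1$ on the diagonal, at most $1+m$ above it, and at most $1-m$ below it.

The lower left entry is nonzero by Lemma 2.1, so $m\le1$. If $m=1$ it is a constant. Adding to $f_2$ the product of $f_1$ with a trigonometric polynomial of degree at most one, we kill the lower right entry. The upper right entry is then constant.

In both cases the new cocycle has degree one and $B\Gamma=O(e^{\pi\Im z})$. By convexity and (2.3), $|\operatorname{tr}A^+|=1$. Lemma A.1 brings the cocycle to the form $\pm A_p(\cdot+\tau)$. We arrange $|\sigma|\le1$ by (P4), at the cost of a factor $e^{\pi\Im z}$. Finally we arrange $|\sigma t|\le\pi/2$ by (P2), and then $|t|<t_0$ by (P3). ∎

## 3. Renormalization

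From now on $\alpha$ is Diophantine. Let $\alpha_0=\alpha$, $\alpha_{n+1}=\{1/\alpha_n\}$ and
$$Q_n=(\alpha_0\cdots\alpha_{n-1})^{-1}=q_n+\alpha_nq_{n-1}.$$
Let $\Pi=\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$.

**Lemma 3.1.** *Let $(\alpha,A)$ be normal. There are a normal cocycle $(\alpha_1,A')$ and an entire matrix function $\Psi$, real on $\mathbb R$ and of determinant $-1$, such that*
$$\Psi(z+\alpha)=\pm A(z)\Psi(z),\qquad \Psi(z+1)A'(z/\alpha)=\Psi(z).\tag{3.1}$$
*If $\Gamma,\Gamma'$ are canonical frames, then for $\Im z>0$,*
$$\Psi(\alpha z)=\Gamma(\alpha z)\operatorname{diag}(e^{\omega(z)},e^{-\omega(z)})\,\Pi\,\Gamma'(z)^{-1},$$
*where $\omega$ is a quadratic polynomial whose nonconstant coefficients are bounded by an absolute constant.*

*Proof.* By [AK, Lemma 4.1], the first equation has a real analytic solution $\Psi_0$ with values in $\mathrm{SL}(2,\mathbb R)$. Multiply it on the right by $\operatorname{diag}(1,-1)$. The second equation then defines a $1$-periodic cocycle $A'_0$, which is homotopic to the identity [AK, §4.5].

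Put $\omega_0(z)=-\pi i\alpha z(z-1)+z\ln\lambda$, with $|\ln\lambda|\le\pi$. Define $\Gamma_0'$ on a half-strip by the formula of the lemma, using $\Psi_0$ and $\omega_0$. It is periodic because $\omega_0(z+1)-\omega_0(z)=\ln\lambda-2\pi i\alpha z$. It is a frame for $A_0'$ because $\omega_0(z+1/\alpha)-\omega_0(z)+2\pi iz$ is an imaginary constant.

Take $B$ from Lemma 2.2, and put $\Psi(z)=\Psi_0(z)B(z/\alpha)^{-1}$. The frame $B\Gamma_0'$ differs from $\Gamma'$ by a diagonal factor with $|k|\le1$. This gives the formula, which extends $\Psi$ to the whole plane. ∎

Equations (3.1) make sense for continuous $A$ and $\Psi$. A lift of the projective action of $\Psi$ to the real line induces lifts for $A$ and $A'$. For these lifts,
$$\nu(A')=\nu(A)/\alpha.\tag{3.2}$$
To see this, note that $A'_m(x/\alpha)=\Psi(x+m)^{-1}\Psi(x)$, and that $\Psi(x+m)=\pm A_k(x+m-k\alpha)\Psi(x+m-k\alpha)$ with $k=[m/\alpha]$. The induced lifts differ from prescribed ones by integers, which are bounded when $\Psi$ is bounded in $C^1([0,2])$.

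Iterating Lemma 3.1 gives normal cocycles $(\alpha_n,A^{(n)})$ and maps $\Psi^{(n)}$, with $A^{(0)}=A$. Fix $n$, and write $q=q_n$, $q'=q_{n-1}$, $Q=Q_n$, $\iota=(-1)^{n-1}$. Put
$$\Phi(z)=\Phi^{(n)}(z)=\Psi^{(0)}(Q_0z/Q)\cdots\Psi^{(n-1)}(Q_{n-1}z/Q),\qquad \Phi_j(z)=A_j(z/Q)\Phi(z).$$
By induction,
$$\Phi_j(z+1)=\pm\Phi_{j+\iota q'}(z),\qquad \Phi_j(z+\alpha_n)A^{(n)}(z)=\pm\Phi_{j-\iota q}(z).\tag{3.3}$$
Moreover, for $\Im z>0$,
$$\Phi(z)=\Gamma(z/Q)\operatorname{diag}(e^{\omega(z)},e^{-\omega(z)})\,\Pi^n\,\Gamma^{(n)}(z)^{-1}.\tag{3.4}$$
The nonconstant coefficients of this quadratic polynomial $\omega$ are still absolutely bounded, since $\sum_{k\le n}Q_k/Q_n$ is.

## 4. *A priori* bounds

We use the Hilbert–Schmidt norm. Put
$$I_n=\max_{|x|\le1}\sum_{|j|\le q}\|\Phi_j(x)\|^2 .$$

**Theorem 4.1.** *There are absolute constants $N_0$, $R_0\ge2$, $c>0$, and constants $C_R$ depending only on $R$, with the following property. Let $\delta_n=\min_{1\le k\le N_0}\|k\alpha_n\|_{\mathbb R/\mathbb Z}$ and $P_n=\delta_n^{-N_0}$. Then*

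(a) $\displaystyle\sum_{|j|\le Rq}\|\Phi_j(z)\|^2\le C_RI_n$ *for* $|\Re z|\le R$, $|\Im z|\le1$;

(b) $\displaystyle\sum_{|j|\le R_0q}\Phi_j(x)^T\Phi_j(x)\ge cI_nP_n^{-1}\,\mathrm{id}$ *for* $|x|\le1$.

*Proof of* (a). Let $m(y)=\max_{|x|\le1}\sum_{|j|\le q}\|\Phi_j(x+iy)\|^2$. The box $\{|x|\le1,|j|\le q\}$ contains a fundamental domain for the lattice spanned by $(1,-\iota q')$ and $(\alpha_n,\iota q)$. Since $A^{(n)}$ is bounded on horizontal strips, (3.3) gives, for $y$ in a bounded set,
$$\sum_{|j|\le Rq}\|\Phi_j(x+iy)\|^2\le C_R\,m(y),\qquad|x|\le R.\tag{4.1}$$
The same holds if the box defining $m$ is moved by at most $q$ in the direction of $j$.

For $\Im z\ge y_0-1$, with $y_0$ a large absolute constant, $e(z)A^{(n)}(z)$ is close to its value at $i\infty$. Hence there is a periodic holomorphic $\hat\Gamma$, absolutely bounded and of determinant one, which diagonalizes $A^{(n)}$ with multiplier $\lambda e(-z)e^{g(z)}$. Here $g=\sum_{k\ge1}g_ke(kz)$ is absolutely bounded. Up to a constant diagonal factor,
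$$\Gamma^{(n)}=\hat\Gamma\operatorname{diag}(e^f,e^{-f}),\qquad f(z)=\sum_{k\ge1}\frac{g_k\,e(kz)}{e(k\alpha_n)-1}.$$

The function $f$ is not uniformly bounded, so we transfer it to the original circle. Let $k'$ be the integer nearest to $k\alpha_n$, and put $\eta_k=k\alpha_n-k'$ and $\tilde k=kq+k'q'$. Then $\tilde k=kQ-\eta_kq'$ and $\tilde k\alpha\equiv-\iota\eta_k/Q \pmod 1$. So at $w=z/Q+j\alpha$,
$$e(\tilde kw)=e(kz)\,e\big(-\eta_k(\iota j+q'z)/Q\big).$$
Define
$$\tilde f(w)=\sum_{k\ge1}\frac{g_k\,e(\tilde kw)}{e(k\alpha_n)-1}.$$
Since $|e(k\alpha_n)-1|\ge4|\eta_k|$, the small divisors cancel in the difference:
$$|\tilde f(z/Q+j\alpha)-f(z)|\le C\quad\text{for }|j|\le q,\ |\Re z|\le1,\ y_0\le\Im z\le y_0+2.$$

In this region, (3.4) gives $\|\Phi_j(z)\|\asymp\|F(z/Q+j\alpha)\|$, with absolute constants. Here
$$F=\Gamma\operatorname{diag}(de^{\pm\tilde f},d^{-1}e^{\mp\tilde f}),$$
where $d$ is a constant and the sign depends on the parity of $n$. The function $F$ is periodic, holomorphic, and bounded at $i\infty$. So $\varphi(y)=\int_0^1\|F(x+iy/Q)\|^2dx$ is nonincreasing for $y\ge y_0$.

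The intervals $j\alpha+[-1/Q,1/Q]$, $|j|\le q$, cover the circle. Hence $m(y_0)\ge cQ\varphi(y_0)$. The discs of radius $1/Q$ about the points $z/Q+j\alpha$ have bounded overlap, so the mean value inequality gives
$$m(y)\le CQ\varphi(y_0)\le Cm(y_0),\qquad y_0+1\le y\le y_0+2.\tag{4.2}$$

Let $M=\max_{0\le y\le y_0+2}m(y)$. The function $\ln\sum_{|j|\le q}\|\Phi_j\|^2$ is subharmonic. By (4.1) and the two constants theorem on $[-2,2]\times[0,y_0+2]$, we have $m(y)\le Cm(0)^\vartheta M^{1-\vartheta}$ for $0\le y\le y_0+1$, with $\vartheta>0$ absolute. Together with (4.2), this gives $M\le Cm(0)$. Now (a) follows from (4.1) and real symmetry.

*Proof of* (b). For $|i|\le q$ put
$$M_R^i(z)=I_n^{-1}\sum_{|j-i|\le Rq}\Phi_j(z)^T\Phi_j(z).$$
For fixed $R$, these functions form a normal family on $|\Im z|<1$ by (a), as all the data vary. No limit of $M_1^i$ is zero, by the remark after (4.1).

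We claim that no limit of $\det M_2^i$ vanishes identically. By (3.3), the three forms
$$M_1^i(x),\qquad M_1^i(x+1),\qquad A^{(n)}(x)^TM^i_1(x+\alpha_n)A^{(n)}(x)$$
are at most $M_2^i(x)$. If the limit of $M_2^i$ had rank one, its kernel would extend to a real analytic line field. That field would be periodic and invariant under the limiting normal cocycle, contrary to Lemma 2.1.

By compactness there is an absolute $N_0$ such that $\det M_2^i$ has at most $N_0$ zeros in a fixed complex neighborhood of $[-1,1]$. Moreover $\det M_2^i(x)\ge c\,\rho(x)^{N_0}$ on $[-1,1]$, where $\rho(x)$ is the minimum of $1$ and the distance to these zeros.

Given $x$, the $N_0+1$ points $\{x+k\alpha_n\}$, $0\le k\le N_0$, are $\delta_n$-separated. So one of them has $\rho\ge\delta_n/2$. At that point $M_2^0\ge c\delta_n^{N_0}\,\mathrm{id}$. We transport this bound to $x$ by boundedly many applications of (3.3). ∎

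The determinant of the sum in (b) equals that of $\sum_{|j|\le R_0q} A_j^TA_j$. Hence
$$I_n\le C(\alpha,n)\quad\text{uniformly over normal }A.\tag{4.3}$$

From now on $\alpha\in\mathrm{KL}$, and constants may depend on $\alpha$ but not on the normal cocycle. We have $\delta_n\ge\alpha_n\cdots\alpha_{n+\ell_0}$ for an absolute $\ell_0$. Therefore
$$P_n=e^{o(n)},\qquad \alpha_n^{-1}=e^{o(n)},$$
and the averages of $-\ln\delta_n$ are bounded. Fix $\delta>0$ such that, for all large $m$, at least half of the $n\le m$ satisfy $\delta_n\ge\delta$. Call these $n$ *good*.

**Theorem 4.2.** *There is $c>0$ such that $I_n\ge ce^{cn}Q_n$ for all $n$.*

*Proof.* For a finitely supported weight $\theta:\mathbb Z\to[0,\infty)$ of total mass $|\theta|$, put
$$D(\theta)=\int_0^1\Big(\det\sum_j\theta_jA_j^TA_j\Big)^{1/2}dx,\qquad d(\theta)=D(\theta)/|\theta|.$$
The functional $D$ is monotone, homogeneous and shift invariant. It is superadditive by Minkowski's determinant inequality. In particular $d\ge1$.

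Let $\theta_n$ be the indicator of $[-2q,2q]$. By (a), $D(\theta_n)\le CI_n$. Let $\theta_n'$ be the sum of $\theta_n$ and its shifts by $\iota q'$ and $-\iota q$. We claim that for good $n$,
$$d(\theta_n')\ge(1+c)\,d(\theta_n).\tag{4.4}$$

The intervals $i\alpha+[0,1/Q)$, $0\le i<q$, are disjoint. Restricting to them the integral of the nonnegative Minkowski defect gives
$$D(\theta_n')-3D(\theta_n)\ge\frac{I_n}Q\sum_{0\le i<q}\int_0^1\Big(\sqrt{\det(M+M'+M'')}-\sqrt{\det M}-\sqrt{\det M'}-\sqrt{\det M''}\Big)dx.$$
Here $M=M_2^i(x)$, $M'=M_2^i(x+1)$ and $M''=A^{(n)}(x)^TM_2^i(x+\alpha_n)A^{(n)}(x)$. It suffices to bound each integral from below by a positive constant.

If this fails, pass to a limit in which the integral vanishes. The limiting forms are positive definite off a discrete set. They are proportional on an interval, hence everywhere. So $M/\sqrt{\det M}$ is periodic and invariant where it is defined.

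The set of points near which it is unbounded is invariant under the limiting rotation, and has at most $N_0$ points modulo $1$. Since $\delta_n\ge\delta$, every orbit of that rotation has more than $N_0$ points. So the set is empty, and $M/\sqrt{\det M}$ extends analytically. This contradicts Lemma 2.1, and (4.4) follows.

For $m>n$, the weight $\theta_m$ dominates the convolution of $\theta_n'/|\theta_n'|$ with the indicator of an interval of length $|\theta_m|-Cq_n$. Hence $d(\theta_m)\ge(1-Cq_n/q_m)\,d(\theta'_n)$. Apply this along good indices separated by a sufficiently large fixed amount. We get $d(\theta_m)\ge ce^{cm}$, and the theorem follows. ∎

## 5. Invariant measures

### 5.1. Sites

Fix an orbit $x_j=x_0+j\alpha$. A time $t$ is a *site of level $n$* if $\{x_t\}<1/Q_n$. Its *coordinate* is $x^t=Q_n\{x_t\}$.

By (3.3), the sites can be listed as $(t_l)$, with $|t_{l+1}-t_l|\in\{q,q+q'\}$, so that their coordinates form an orbit of the rotation by $\alpha_n$. For a solution $w$ of $A$, the vectors $\Phi(x^{t_l})^{-1}w(t_l)$ form, up to signs, a solution of $A^{(n)}$. The sites of level $n+1$ are those of level $n$ with coordinate in $[0,\alpha_n)$.

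Put $|w|_t=|\Phi(x^t)^{-1}w(t)|$. Theorem 4.1 says that
$$cI_nP_n^{-1}|w|_t^2\le\sum_{|j-t|\le R_0q}|w(j)|^2\le CI_n|w|_t^2.\tag{5.1}$$

*No nonzero solution is square summable.* Indeed, for good $n$ take sites $t,t'$ with $|t|\le2q$ and $(R_0+1)q\le t'\le(R_0+3)q$. Then $|w|_t\asymp|w|_{t'}$. So (5.1) gives $\sum_{j\ge q_n}|w(j)|^2\ge c|w(0)|^2$ for arbitrarily large $n$.

### 5.2. Decay of mass

An *invariant measure* is a $1$-periodic measure $\mu$ on $\mathbb R$, with values in real symmetric matrices, such that
$$\mu(dx+\alpha)=A(x)\,\mu(dx)\,A(x)^T.$$
It is *positive* if it is nonzero and its values are positive semidefinite. In that case we put $|\mu|=\operatorname{tr}\mu([0,1))$.

A normal cocycle has a positive invariant measure. Take a bounded solution $w$, and a limit of the normalized sums $\sum_{|j|\le\ell}w(j)w(j)^T\delta_{x_j}$. The limit is invariant because $w\notin\ell^2$. Positive invariant measures have no atoms, since an atom would give a square summable solution.

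For a periodic $U$ with values in $\mathfrak{sl}(2,\mathbb R)$, put
$$\langle U,\mu\rangle=\int_{[0,1)}\operatorname{tr}(\Omega^{-1}U\,d\mu).$$
This is the integral of the quadratic form $w\mapsto\det(w,Uw)$. It vanishes on the *coboundaries*
$$\delta Y=A^{-1}Y(\cdot+\alpha)A-Y$$
with $Y$ periodic. For $A=A_p$ and $\mu$ positive, $\langle U_t,\mu\rangle>0$. This is clear from (P2) if $\sigma\neq0$. If $\sigma=0$, invariance shows that $\mu_{11}=0$ forces $\mu_{22}=0$.

The renormalization of $\mu$ is the measure
$$\mu'(B)=\alpha^{-1}\int_{\alpha B}\Psi^{-1}\,d\mu\,\Psi^{-T},$$
which is invariant under $A'$. Let $\mu_n$ be the $n$-th renormalization. Integrate (b) against $\mu_n$, and use that the intervals $j\alpha+[0,1/Q)$, $|j|\le R_0q$, have bounded overlap. For positive $\mu$ we obtain
$$|\mu_n|\le CP_nQ_nI_n^{-1}|\mu|\le Ce^{-cn}|\mu|.\tag{5.2}$$

Suppose that $Y$ is continuous on $\mathbb R$, that $U,U'$ are periodic, and that
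$$\delta Y=U,\qquad Y(x+1)-Y(x)=\Psi(x)U'(x/\alpha)\Psi(x)^{-1}.\tag{5.3}$$
Integrating the first equation over $[0,1)$ gives
$$\langle U',\mu'\rangle=-\alpha^{-1}\langle U,\mu\rangle.\tag{5.4}$$
Differentiating (3.1) in a parameter gives (5.3) with $Y=\dot\Psi\Psi^{-1}$, $U=A^{-1}\dot A$ and $U'=-(A')^{-1}\dot A'$.

Differentiating instead in $x$, we find that $\langle A^{-1}\partial_xA,\mu\rangle$ is unchanged by renormalization. By (5.2), for positive $\mu$,
$$\langle A^{-1}\partial_xA,\mu\rangle=0.\tag{5.5}$$

### 5.3. The Cauchy transform

For $z\notin\mathbb R$, put
$$X_\mu(z)=\int_{[0,1)}\cot\pi(x-z)\,d\mu(x)\,\Omega .$$
We say that $X_\mu$ has *jump* $\mu\Omega$. Multiplying by a holomorphic function multiplies the jump by that function, and a function with zero jump extends across $\mathbb R$.

By invariance, $U_\mu:=\delta X_\mu$ has zero jump. Since $X_\mu$ is bounded at $\pm i\infty$, the function $AU_\mu$ is a real trigonometric polynomial of degree at most one. For positive $\mu$ it has size $O(|\mu|)$.

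Since $\det\Psi=-1$, the function
$$Y_\mu(z)=X_\mu(z)+\Psi(z)X_{\mu'}(z/\alpha)\Psi(z)^{-1}$$
also has zero jump. By (3.1), it satisfies (5.3) with $U=U_\mu$ and $U'=U_{\mu'}$. The next lemma is where the exponential size of $\Psi$ cancels.

**Lemma 5.1.** *Let $\mu$ be positive, and let $Y_k$ be the function $Y_{\mu_k}$ formed at the $k$-th step. Then $\max_{[0,2]}\|Y_k\|\le CP_{k+1}\alpha_k^{-1}|\mu_k|$.*

*Proof.* Apply Theorem 4.1 and (5.2) to one step starting from $A^{(k)}$. Let $I$ be the corresponding value of $I_1$. On discs $|z-x|\le\alpha_k$ with $x\in[0,2]$, we get
$$\|\Psi^{(k)}\|^2\le CI,\qquad |\mu_{k+1}|\le CP_{k+1}|\mu_k|/(\alpha_kI).$$
Hence $\|Y_k(z)\|\le CP_{k+1}|\mu_k|/|\Im z|$ there. Apply the maximum principle to $(\alpha_k^2-(z-x)^2)Y_k(z)$. ∎

Let $A=A_p$ and $U_\sigma=A_p^{-1}\partial_\sigma A_p$. The coefficient of $e(z)$ in $AU_\mu$ is $[X_\mu(-i\infty),A^+]$, which has trace zero. So this deformation preserves $|\operatorname{tr}A^+|$ to first order. By Lemma A.2,
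$$U_\mu=\delta Y^0+\tau A^{-1}\partial_xA+\xi_\sigma U_\sigma+\xi_tU_t,\tag{5.6}$$
with a real constant matrix $Y^0$. The coefficients are linear in $\mu$ and depend continuously on $(p,\mu)$.

**Theorem 5.2.** *A normal cocycle has a unique positive invariant measure with $|\mu|=1$. For this measure, $\xi_\sigma\ne0$ and $\xi_\sigma\langle U_\sigma,\mu\rangle+\xi_t\langle U_t,\mu\rangle=0$.*

*Proof.* We may take $A=A_p$. Let $\mu,\tilde\mu$ be positive invariant measures. By (5.4) and (5.2),
$$|\langle U_\mu,\tilde\mu\rangle|=Q_n^{-1}|\langle U_{\mu_n},\tilde\mu_n\rangle|\to0.$$
With (5.5), this gives
$$\xi_\sigma(\mu)\langle U_\sigma,\tilde\mu\rangle+\xi_t(\mu)\langle U_t,\tilde\mu\rangle=0.$$
By linearity, the same holds with $\mu$ replaced by a real linear combination $\rho$ of positive invariant measures.

Suppose that $\xi_\sigma(\rho)=0$. Then $\xi_t(\rho)=0$. The coefficient of $e(z)$ in (5.6) gives $[X_\rho(-i\infty)-Y^0,A^+]=2\pi i\tau A^+$. Taking the trace, $\tau=0$. Therefore
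$$\delta(X_\rho-Y^0)=0,\qquad X_\rho(-i\infty)-Y^0=\zeta\big(A^+-\tfrac12\operatorname{tr}A^+\big)\quad\text{for some }\zeta\in\mathbb C.\tag{5.7}$$

We first show that $\rho$ cannot be positive. If it were, the imaginary part of the left side of the second equation would be $-\rho([0,1))\Omega$. This matrix is nonzero and has determinant $\ge0$. On the other hand, $\Im(\zeta A^+)$ is a real multiple of some $V_be^{tJ}Z(x)$. It has negative determinant if $\sigma\ne0$, and zero determinant and nonzero trace if $\sigma=0$, unless it is zero. So its traceless part is zero or has negative determinant, a contradiction. Thus $\xi_\sigma(\mu)\ne0$.

Now choose $\rho=\mu-r\tilde\mu$ with $\xi_\sigma(\rho)=0$. Put $\Theta=\Gamma\operatorname{diag}(1,-1)\Gamma^{-1}$, and define $\Theta^{(n)}$ likewise from $\Gamma^{(n)}$. In the canonical frame, the first equation of (5.7) shows that $X_\rho-Y^0=\zeta'\Theta$ in the upper half-plane, with $\zeta'$ constant.

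By (3.4), conjugation by $\Phi^{-1}$ takes $\Theta$ to $\pm\Theta^{(n)}$. It takes the jump $\rho\Omega$ to $\pm\rho_n\Omega$. By Liouville's theorem, $\zeta'\Theta^{(n)}=\pm X_{\rho_n}+\text{const}$. By (5.2), $X_{\rho_n}\to0$ on $\Im z\ge1$.

If $\zeta'\ne0$, a limit of the $A^{(n)}$ therefore commutes with a constant traceless involution. A real eigenline of this involution is an invariant line field, and a nonreal one gives an invariant conformal structure. Both contradict Lemma 2.1. So $\zeta'=0$, $X_\rho$ is constant, and $\rho=0$. ∎

Denote this measure by $\mu_A$, or by $\mu_p$ when $A=A_p$. By uniqueness it depends continuously on $A$ in the weak topology. The *slope*
$$\Lambda(p)=-\langle U_\sigma,\mu_p\rangle/\langle U_t,\mu_p\rangle=\xi_t/\xi_\sigma$$
is thus continuous on $K$.

### 5.4. Comparison of rotation numbers

**Lemma 5.3.** *Let $\mathcal U$ be a compact set of continuous maps $\mathbb R/\mathbb Z\to\mathfrak{sl}(2,\mathbb R)$, and let $\varepsilon>0$. There is $r>0$ with the following property. Let $A$ be normal, and let $U\in\mathcal U$ satisfy $\langle U,\mu_A\rangle\ge\varepsilon$. If $0<s<r$ and continuous cocycles $B_1,B_2$ satisfy*
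$$\|B_1-A\|<r,\qquad\|B_1^{-1}B_2-\mathrm{id}-sU\|<rs,$$
*then $\nu(B_2)\ge\nu(B_1)$, for nearby lifts.*

*Proof.* There is a continuous periodic $Y$ such that $\Omega^{-1}(U+\delta Y)$ is everywhere positive definite. Otherwise the Hahn–Banach theorem gives a positive measure which annihilates all coboundaries, hence is invariant, and which pairs nonpositively with $U$.

For small $r$, the cocycle $e^{sY(\cdot+\alpha)}B_2e^{-sY}$ then turns every direction further than $B_1$ does. It has the same rotation number as $B_2$. The same $Y$ works for nearby pairs $(A,U)$, and compactness gives a uniform $r$. ∎

Let $f,g$ be continuous functions near $0$ with $f(0)=g(0)=0$ and $g$ nondecreasing. We say that $f$ is *tangent* to $g$ if there is $\kappa>0$ such that, for every $\varepsilon>0$ and all small $s$,
$$g(\kappa s-\varepsilon|s|)\le f(s)\le g(\kappa s+\varepsilon|s|).$$
A family of tangencies is *uniform* if $\kappa$ stays in a compact subset of $(0,\infty)$ and the meaning of "small" depends only on $\varepsilon$. Tangency is transitive, and it is symmetric for nondecreasing functions. Uniform tangencies pass to limits.

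Put $f_p(s)=\tilde\nu(\sigma,t+s)-\tilde\nu(\sigma,t)$.

**Corollary 5.4.** *Let $p\in K$, and let $B_s=A_p(\mathrm{id}+sU+o(s))$ be continuous cocycles with $\langle U,\mu_p\rangle>0$. Then $\nu(B_s)-\nu(B_0)$ is tangent to $f_p$. The tangency is uniform if $U$ stays in a compact set, the pairing is bounded below, and the $o(s)$ is uniform.*

*Proof.* Take $\kappa=\langle U,\mu_p\rangle/\langle U_t,\mu_p\rangle$. Apply Lemma 5.3 to $\pm(U-\kappa U_t)+\varepsilon U_t$. ∎

## 6. Regularity of the holonomy

**Theorem 6.1.** *There is a bounded function $\Lambda'$ on $K$ such that*
$$\Lambda(\sigma,t+s)-\Lambda(\sigma,t)=\Lambda'(\sigma,t)\,s+o(s),$$
*uniformly over pairs of points of $K$.*

*Proof.* Let $A,\mu$ correspond to $p=(\sigma,t)$, and let $\tilde A,\tilde\mu$ correspond to $\tilde p=(\sigma,t+s)$.

Form the right side of (5.6) at $\tilde A$, keeping the coefficients found at $A$. The result is $U_\mu+sU^1+O(s^2)$, with $U^1$ continuous in $(p,x)$. By (5.5), its pairing with $\tilde\mu$ is
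$$\xi_\sigma\,\langle U_t(\tilde p),\tilde\mu\rangle\,\big(\Lambda(p)-\Lambda(\tilde p)\big).$$
The first two factors are continuous and bounded away from zero. So it suffices to prove that $\langle U_\mu,\tilde\mu\rangle$ equals $s$ times a bounded function of $p$, plus a uniform $o(s)$.

*Decomposition into scales.* Let $u$ be a bounded nonzero solution of $\tilde A$ along an orbit $(x_j)$. For a sequence of numbers $b_m$ attached to some set of times $m$, write
$$\sum\nolimits^*b_m=\lim_{\ell\to\infty}\ \sum_{|m|\le\ell}b_m\Big/\sum_{|j|\le\ell}|u(j)|^2 .$$
The denominator tends to infinity, so bounded boundary terms do not contribute. By Theorem 5.2, the limits below are integrals of piecewise continuous functions against the nonatomic measure $\tilde\mu$.

Let $u^j$ be the solution of $A$ with $u^j(j)=u(j)$. All renormalizations below are those of $A$. Let $m$ be a site of level $k$. For a matrix $V$ and a solution $w$ of $A$, put
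$$V[w]_m=\det\big(w(m),\ \Phi^{(k)}(x^m)\,V\,\Phi^{(k)}(x^m)^{-1}w(m)\big).$$
Then $|V[w]_m|\le\|V\|\,|w|_m^2$. Summing over the sites of level $k$, define
$$T_k=\sum\nolimits^*U_{\mu_k}(x^m)[u^m]_m .$$
Thus $T_0=\langle U_\mu,\tilde\mu\rangle$.

Let $m^-$ denote the site preceding $m$ in the list $(t_l)$, and put $\hat Y^m=Y_k(x^{m^-}+\alpha_k)$. The first equation of (5.3) gives, for every solution $w$ of $A$,
$$U_{\mu_k}(x^{m^-})[w]_{m^-}=\hat Y^m[w]_m-Y_k(x^{m^-})[w]_{m^-}.$$
If $m$ is not a site of level $k+1$, then $\hat Y^m=Y_k(x^m)$. Otherwise $\hat Y^m=Y_k(x^m+1)$. In that case the second equation of (5.3) identifies $(\hat Y^m-Y_k(x^m))[u^m]_m$ with the term of $T_{k+1}$ at $m$. Summing by parts,
$$T_k-T_{k+1}=\sum\nolimits^*\big(\hat Y^m[u^{m^-}]_m-\hat Y^m[u^m]_m\big).\tag{6.1}$$

*Estimates at one scale.* We use variation of constants, as in [JL]. Let $\|u\|_m$ be the $\ell^2$ norm of $u$ on the window $|j-m|\le R_0q_k$. These windows have bounded overlap, so $\sum^*\|u\|_m^2\le C$.

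The solution $u^{j+1}-u^j$ takes the value $(\tilde A-A)(x_j)u(j)$ at time $j+1$. Also $\|\Phi_i^{-1}\|=\|\Phi_i\|$. By Cauchy–Schwarz and (a), for $j$ in the window,
$$|u^j-u^m|_m\le C|s|\,I_k^{1/2}\|u\|_m .\tag{6.2}$$
Since $u^j(j)=u(j)$, it follows that $u^m$ has $\ell^2$ norm at most $(1+C|s|I_k)\|u\|_m$ on the window. By (5.1),
$$|u^m|_m\le C(P_k/I_k)^{1/2}(1+|s|I_k)\|u\|_m.\tag{6.3}$$

Let $n$ be the largest integer such that $|s|I_k\le1$ for all $k\le n$. By (4.3), $n\to\infty$ uniformly as $s\to0$. For $k\le n$, we combine (6.1)–(6.3) with Lemma 5.1 and (5.2):
$$|T_k-T_{k+1}|\le C|s|\,P_kP_{k+1}\alpha_k^{-1}|\mu_k|\le C|s|e^{-ck}.$$
At the next level $|s|I_{n+1}>1$. So (6.3), (5.2) and Theorem 4.2 give
$$|T_{n+1}|\le C|\mu_{n+1}|\,P_{n+1}\,s^2I_{n+1}\le CP_{n+1}^2Q_{n+1}s^2\le C|s|\,P_{n+1}^2\frac{Q_{n+1}}{I_n}\le C|s|e^{-cn}.$$
Thus $T_0=O(s)$. More precisely, for each fixed $k_0$ and all small $s$,
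$$\Big|T_0-\sum_{k<k_0}(T_k-T_{k+1})\Big|\le C|s|e^{-ck_0}.$$

*Convergence.* Fix $k$. Telescope each term of (6.1) over the times between $m^-$ and $m$, and use $\tilde A=A(\mathrm{id}+sU_t+O(s^2))$. This gives
$$T_k-T_{k+1}=s\int F_k\,d\tilde\mu+O_k(s^2).$$
Here $F_k$ is a field of quadratic forms on the circle which does not depend on $s$. Its discontinuities lie in a finite set depending only on $\alpha$ and $k$. Between them it is bounded in $C^1$, uniformly in $p$, by (4.3) and Theorem 4.1.

The measures $\mu_p$ form a compact continuous family without atoms. Hence $\int F_k\,d\tilde\mu\to\int F_k\,d\mu$ uniformly as $s\to0$. Together with the tail estimate, this proves the theorem. ∎

**Corollary 6.2.** *Let $a\in(0,1)$ be nonresonant and $|\sigma|\le1$. There is a unique $t$ with $\tilde\nu(\sigma,t)=a$, and $(\sigma,t)\in K$. Call this point $p(\sigma,a)$. Then $f_{p(\sigma,a)}$ is tangent to $f_{p(0,a)}$, uniformly in $\sigma$ and $a$.*

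*Proof.* For $a\in[0,1]$, let $[t_a^-(\sigma),t_a^+(\sigma)]$ be the level set $\{\tilde\nu(\sigma,\cdot)=a\}$. We consider $t_0^-$ and $t_1^+$ only for $|\sigma|\ge\sigma_0$. We call the graphs of these functions *leaves*. They lie in $K$, by the choice of $t_*$.

Every leaf is differentiable with slope $\Lambda$. Indeed, let $t=t_a^+(\sigma)$ and $\Lambda=\Lambda(\sigma,t)$. Apply Lemma 5.3 to $\pm(U_\sigma+\Lambda U_t)+\varepsilon U_t$. For small $s$ and small $\eta>0$, it gives
$$\tilde\nu(\sigma+s,\,t+\Lambda s-\varepsilon|s|)\le a<\tilde\nu(\sigma,t+\eta)\le\tilde\nu(\sigma+s,\,t+\eta+\Lambda s+\varepsilon|s|).$$
Letting $\eta\to0$, we get $|t_a^+(\sigma+s)-t-\Lambda s|\le\varepsilon|s|$. The argument for $t_a^-$ is symmetric.

By Theorem 6.1 and Gronwall's inequality, the distance between two leaves changes by a bounded factor. For nonresonant $a$ we have $t_a^-(0)=t_a^+(0)$, so $t_a^-\equiv t_a^+$. The level sets of $0$ and $1$ have length at least $1$ when $|\sigma|\le\sigma_0$. So their length is bounded below for all $|\sigma|\le1$.

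For two distinct leaves $t_1,t_2$, Theorem 6.1 gives
$$\frac{d}{d\sigma}\ln|t_2-t_1|=\Lambda'(\sigma,t_1(\sigma))+o(1),$$
uniformly as their distance tends to zero. Therefore
$$(t_2-t_1)(0)=(\kappa+o(1))\,(t_2-t_1)(\sigma),$$
where $\kappa\asymp1$ depends only on $t_1$ and $\sigma$.

Take $t_1=t_a^\pm$, and apply these distance estimates to the endpoints of the level set containing $t_1(\sigma)+s$. We find that the corresponding level set at $\sigma=0$ contains a point $t_1(0)+\kappa s+o(s)$. This is the asserted tangency. ∎

## 7. Proofs of Theorems A and B

For nonresonant $a\in\mathbb R$, let $E_a$ be the unique energy with $N_\alpha(E_a)=\{a\}$, and put
$$g_{\alpha,a}(s)=N_\alpha(E_a+s)-N_\alpha(E_a).$$
By (P1), (P2) and Corollary 6.2:

> (∗) If $p\in K$ and $\nu(A_p)=a$ is nonresonant, then $f_p$ is tangent to $g_{\alpha,a}$, uniformly in $p$.

*Proof of Theorem A.* By Lemma 2.2, a fixed conjugacy, translation and sign take $S_{v,E_0}$ to some $A_p$ with $p\in K$. Apply them to the family $S_{v,E_0-s}$. In the original coordinates, the derivative of this family is $U=\Omega\operatorname{diag}(1,0)$. It pairs positively with any positive invariant measure, as in §5.2. By Corollary 5.4, the function $N_v(E_0)-N_v(E_0-s)$ is tangent to $f_p$.

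Since $E_0$ is in the support of $dN_v$, the function $f_p$ is not constant near $0$. So $p$ is a limit of points on its vertical line with nonresonant rotation number. Passing to the limit in (∗), we find that $f_p$ is tangent to $N_\alpha(E+s)-N_\alpha(E)$ for some $E\in\Sigma_\alpha$. Modulo $\mathbb Z+\alpha\mathbb Z$,
$$N_\alpha(E)\equiv\nu(A_p)\equiv-N_v(E_0).$$
Put $E_1=-E$ and use the symmetry of $N_\alpha$. The intermediate value theorem turns the tangency into the stated identity. ∎

*Proof of Theorem B.* Consider the following assertion.

> $\mathrm U(\alpha,\alpha',\varrho)$: for each $\gamma\in\mathbb Z+\alpha'\mathbb Z$, the function $\varrho\,g_{\alpha,a}$ is tangent to $g_{\alpha',\varrho a+\gamma}$, uniformly over nonresonant $a$ in bounded sets.

It is preserved by inversion and composition of triples. We prove it in three steps.

*Step 1: $\mathrm U(\alpha,\alpha,1)$.* By (2.2), $f_{(1,t)}=f_{(-1,t-\pi\alpha)}$, and the rotation numbers at these two points differ by $\alpha$. Reduce $t$ modulo the period, and apply (∗) at both points. Thus $g_{\alpha,a}$ is uniformly tangent to $g_{\alpha,a-\alpha}$. Now iterate.

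*Step 2: $\mathrm U(\alpha,\alpha_1,1/\alpha)$.* Let $p=p(0,a)$ and $B_s=A_{(0,t+s)}$, and renormalize $B_0$ by Lemma 3.1. By (4.3) and Theorem 4.1, $\Psi$ is bounded in $C^1([0,2])$, uniformly in $a$. On $[0,\alpha]$ put
$$\Psi_s(x)=\exp\Big(\tfrac x\alpha\ln\big(B_s(0)B_0(0)^{-1}\big)\Big)\Psi(x).$$
Extend $\Psi_s$ by the first equation of (3.1) for $B_s$. The second equation then defines continuous cocycles $B'_s=A'(\mathrm{id}+sU'+O(s^2))$, with $U'$ in a compact set. By (5.4), $\langle U',\mu_{A'}\rangle$ is bounded below by a positive constant.

By (3.2), Corollary 5.4 and (∗), the function $\alpha^{-1}g_{\alpha,a}$ is uniformly tangent to $g_{\alpha_1,a/\alpha+\gamma(a)}$. Here $\gamma(a)$ lies in a finite subset of $\mathbb Z+\alpha_1\mathbb Z$. Step 1 for $\alpha_1$ replaces $\gamma(a)$ by any prescribed $\gamma$.

*Step 3: the general case.* For large $n$, the numbers $\varrho/Q_n$ and $\varrho/Q_{n+1}$ form a basis of $\mathbb Z+\alpha'\mathbb Z$. Their coefficients of $\alpha'$ have opposite signs and increasing moduli. So they are the errors of consecutive convergents of $\alpha'$ [HW, Theorems 172 and 175]. Hence $\alpha_n=\alpha'_m$ and $\varrho=Q_n(\alpha)/Q_m(\alpha')$ for some $m$. The assertion follows from Step 2.

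*Gap endpoints.* Let $a\downarrow0$ in Step 1. The germ of $N_\alpha$ at $\min\Sigma_\alpha$ is then tangent to its germ at the right end of the level set $\{N_\alpha=\{k\alpha\}\}$, for each $k$. The first germ is constant on the left, so the second is too. Thus every labelled gap is open. Each point of $\Sigma_\alpha$ with resonant label is therefore an endpoint of exactly one gap.

*Construction of $h$.* Let $\mathcal E$ be the set of energies near $E$ at which $N_\alpha$ is nonresonant. It is dense in $\Sigma_\alpha$ near $E$. On $\mathcal E$, define $h$ by $N_{\alpha'}\circ h=\varrho N_\alpha+\gamma$. By the assumption on endpoints, $h$ is defined, it tends to $E'$ at $E$, and its image is the corresponding set near $E'$.

For $x,y\in\mathcal E$, the point $h(y)$ is the only one with its value of $N_{\alpha'}$. So the uniform tangency at $x$ gives
$$h(y)-h(x)=\kappa(x)(y-x)+o(|y-x|)$$
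uniformly, with $\kappa\asymp1$. Exchanging $x$ and $y$ shows that $\kappa$ is uniformly continuous.

Both $h$ and $\kappa$ extend to the closure of $\mathcal E$. By Whitney's extension theorem, $h$ extends to a $C^1$ map near $E$ with $h'(E)>0$. It maps gaps to gaps, so the identity $N_{\alpha'}\circ h=\varrho N_\alpha+\gamma$ holds in a full neighborhood of $E$. ∎

## Appendix A. Loops of degree one

Let $H=\operatorname{diag}(1,-1)$ and $G=\left(\begin{smallmatrix}0&\sigma^2\\1&0\end{smallmatrix}\right)$, so that $Z=\sigma H\cos2\pi x+G\sin2\pi x$.

**Lemma A.1.** *Let $A:\mathbb R/\mathbb Z\to\mathrm{SL}(2,\mathbb R)$ be a trigonometric polynomial of degree one, homotopic to the identity, with $\operatorname{tr}A^+\ne0$. Up to sign, translation and constant conjugacy, $A=A_{b,\sigma,t}$ with $b>|\sigma|$.*

*Proof.* Write $A=A^0+X\cos2\pi x+Y\sin2\pi x$. The determinant is a quadratic form of signature $(2,2)$. The identity $\det A=1$ says that $A^0,X,Y$ are mutually orthogonal for this form, and that $\det X=\det Y=1-\det A^0$.

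Suppose $\det X>0$. Then $\det A^0\le0$, so shrinking $A^0$ to zero keeps the determinant positive. The resulting loop is $X(\cos2\pi x+X^{-1}Y\sin2\pi x)$, which has degree $\pm1$. This is excluded.

So $\det X=-\sigma^2$ and $\det A^0=1+\sigma^2$. Put $V=A^0/\sqrt{1+\sigma^2}$. The matrices $V^{-1}X$ and $V^{-1}Y$ are traceless, anticommute, and have square $\sigma^2\,\mathrm{id}$. If $\sigma=0$ they are proportional. After a constant conjugacy, a translation and a choice of the sign of $\sigma$, we get $A=VW$.

Next, $V=\pm e^{sJ}V_be^{tJ}$ with $b>|\sigma|$. For $\sigma\ne0$ this is the Cartan decomposition, and for $\sigma=0$ it is the Bruhat decomposition. In both cases $\operatorname{tr}A^+\ne0$ excludes degeneracy. Conjugate by $e^{-sJ}$ and use (2.1). ∎

**Lemma A.2.** *Let $A=A_{b,\sigma,t}$ with $b>|\sigma|$. Every real trigonometric polynomial $u$ of degree at most one with $\operatorname{tr}(A^{-1}u)=0$ can be written uniquely as*
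$$u=[Y^0,A]+\tau\,\partial_xA+\xi_b\,\partial_bA+\xi_\sigma\,\partial_\sigma A+\xi_t\,\partial_tA,\qquad Y^0\in\mathfrak{sl}(2,\mathbb R).$$

*Proof.* The entries of $A$ are sections of $\mathcal O(2)$ without a common zero. Two generic linear combinations of them are coprime quadratics, and these generate all quartics. So the condition $\operatorname{tr}(A^{-1}u)=0$ defines a space of dimension $12-5=7$. It remains to show that the seven displayed directions are independent.

Suppose the right side vanishes. Since $W=\sqrt{\det A^0}\,(A^0)^{-1}A$, we get $[Y^0,W]+\tau\partial_xW+\xi_\sigma\partial_\sigma W=0$. Its cosine coefficient is
$$\sigma[Y^0,H]+2\pi\tau G+\xi_\sigma H=0.$$
Hence $\xi_\sigma=0$. The sine coefficient is then $[Y^0,G]=2\pi\tau\sigma H$. These two equations give $Y^0=sJ$ and $\tau=-\sigma s/\pi$ for some $s$.

The constant coefficient of $A$ now gives
$$s\,(V_b^{-1}JV_b-J)-\xi_b\,H/b+\xi_tJ=0 .$$
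The matrices $H$, $J$ and $V_b^{-1}JV_b=\left(\begin{smallmatrix}0&-b^2\\\sigma^2/b^2&0\end{smallmatrix}\right)$ are independent, because $b>|\sigma|$. So all the coefficients vanish. ∎
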